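# Degree growth for some super quantum knot invariants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every non-trivial knot, the degree of the Links–Gould polynomial associated with $U_q(\mathfrak{gl}_{N|1})$ grows linearly with the even integer $N$. The proof turns degenerations of a state sum into surfaces in the exterior of the knot.

## Introduction

Since Seifert, the degree of the Alexander polynomial has been the basic lower bound for the genus of a knot. It says nothing about the many knots whose Alexander polynomial is $1$. Categorification is one remedy, since knot Floer homology detects the genus [OS]. Another possible remedy is to keep polynomials and to replace $\mathfrak{gl}_{1|1}$ by a larger Lie superalgebra.

Robert and Wagner [RW] gave state sums for the invariants associated with the exterior powers of the standard representation of $U_q(\mathfrak{gl}_{N|M})$. For $M=1$ and $n\ge N$, the renormalized invariant of a knot $K$ labeled by $n$ is the value at $x=q^n$ of a Laurent polynomial $LG_N(K;x,q)$, the generalized Links–Gould polynomial [GP1]. Its value at $x=q^N$ is their invariant $Q_{N|1}$, which specializes to the Kashaev invariant. Writing $\deg$ for the breadth in $x^2$, one has
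$$N\deg\Delta_K\le \deg LG_N(K)\le 2N\,g(K).$$
The first inequality follows from the work of Kohli and Patureau-Mirand [KP]. The second is due to Kohli–Tahar [KT] for $N=2$ and to Garoufalidis–López Neumann [GLN] in general.

The authors of [GLN] ask whether super quantum invariants detect the genus. The difficulty is to bound their degree from below when the Alexander polynomial is of no help. The polynomials $LG_N$ alone cannot detect the genus, because they are invariant under mutation. In this paper we show that their genus bound nevertheless stays away from zero: **for every non-trivial knot $K$ there is an $\epsilon>0$ such that**
$$\deg LG_N(K)\ge \epsilon N\qquad\text{for all large even }N$$
(Theorem 4.1). Thus these degrees detect the unknot, and the genus bound, rounded up to an integer, is sharp for every knot of genus one.

We first show that the exponents at $x=0$ of a recursion for the colored Jones polynomial are bounded in terms of Euler characteristics of surfaces. In particular, a negative exponent produces a spanning disc. We then pass from $\mathfrak{gl}_{0|2}$ to $\mathfrak{gl}_{N|1}$ at a root of unity, as in [RW], but keeping the variable $x$.

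Several ideas are borrowed. A relation between colored Jones polynomials and Euler characteristics of surfaces is predicted by the strong slope conjecture [KaT], and one is known for the 3D-index [GHHR]. Obtaining normal surfaces from degenerations of gluing equations is classical (see [T]), and the $R$-matrix state sum is matched with such equations in [DG]. The filtration of Section 1 imitates that of Kashiwara and Malgrange. The specialization in Appendix A is a case of a conjecture of Geer and Patureau-Mirand [GP2], and the factorization in Lemma 4.3 is a version of a theorem of Willetts [W]. A proof that the Jones polynomial detects the unknot is claimed in [CC]; we do not use it.

We do not settle the question of [GLN]. Our surfaces need not be essential, and we obtain no bound of the form $\deg LG_N\ge c\,Ng(K)$.

### Outline of the paper

- Section 1 contains the facts on $q$-difference equations that we need.
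- Section 2 bounds the exponents of a general state sum.
- Section 3 builds the surfaces.
- Section 4 proves the main theorem.
- Appendix A compares $\mathfrak{gl}_{N|1}$ with $\mathfrak{gl}_{0|2}$ through skew Howe duality.

## 1. Some $q$-difference equations

In Sections 1 to 3, $q$ is a transcendental positive real number. Set $\{m\}=q^m-q^{-m}$ and $\{m\}!=\{1\}\cdots\{m\}$. The symbol $\sigma$ satisfies $\sigma x=qx\sigma$ and commutes with all other variables. For a field $\Bbbk\supset\mathbb C$, consider the Noetherian rings
$$\mathcal A=\Bbbk[x]_{(x)}\langle\sigma^{\pm1}\rangle,\qquad \mathcal A'=\mathbb C[x,s]_{(x,s-1)}\langle\sigma^{\pm1}\rangle .$$

**Lemma 1.1** (Artin–Rees). *If $M'\subset M$ are finitely generated modules over $\mathcal A$ or $\mathcal A'$, then $x^kM\cap M'\subset xM'$ for some $k$.*

*Proof.* The submodules $\{v\in M: x^jv\in M'\}$ increase with $j$, so they coincide for $j=k-1$ and $j=k$ when $k$ is large. ∎

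Let $V$ be a finite-dimensional $\Bbbk(x)$-vector space with a compatible action of $\mathcal A$. Every vector is killed by an operator which is non-zero modulo $x$. Hence $M/xM$ is finite-dimensional over $\Bbbk$ for every finitely generated submodule $M$.

Fix $c\in\mathbb C^*$ and an operator $U\in\Bbbk^*\sigma^\ell$ with $\ell>0$. Denote by $\mathrm{Sp}(M)$ the set of eigenvalues of $U$ on $M/xM$, and set
$$V_i=\{v\in V:\ cq^j\notin \mathrm{Sp}(\mathcal Av)\text{ for all integers }j<i\}.$$

**Lemma 1.2.** *If $M'\subset M$ are finitely generated submodules, then $\mathrm{Sp}(M')\subset q^{\ell\mathbb N}\mathrm{Sp}(M)$. The $V_i$ are submodules, and $U-c$ is locally nilpotent on $V_0/V_1$.*

*Proof.* One has $\mathrm{Sp}(xM)=q^\ell\mathrm{Sp}(M)$. By Lemma 1.1, $M'/xM'$ is a subquotient of some $M/x^kM$. This gives the first statement. The second follows, since $\mathrm{Sp}(M_1+M_2)\subset\mathrm{Sp}(M_1)\cup\mathrm{Sp}(M_2)$.

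Let $v\in V_0$, $M=\mathcal Av$ and $M'=(U-c)^mM+xM$ with $m$ large. Then $M'/xM'$ is an extension of $M'/xM$ by a quotient of $xM/x^2M$. Neither has the eigenvalue $c$, so $M'\subset V_1$. ∎

Let $\mathcal G_k$ be the space of germs at $n=+\infty$ of sequences $f(n,t)$ of Laurent polynomials in $t=(t_1,\dots,t_k)$. The following operators act on it: $x=q^n$, the shift $\sigma\colon n\mapsto n+1$, the $t_j$, and the substitutions $z_j\colon t_j\mapsto qt_j$. Let $\mathcal D_k$ be the quantum torus on these generators. The space $\mathcal G_k$ is torsion-free over $\mathbb C[x^{\pm1},t^{\pm1}]$.

**Definition 1.3.** A germ $f$ is *holonomic* if its images under the words of length at most $m$ in the generators and their inverses span a space of dimension $O(m^{k+1})$.

In this case $V(f)=\mathbb C(x,t)\otimes_{\mathbb C[x^{\pm1},t^{\pm1}]}\mathcal D_kf$ is finite-dimensional and contains $\mathcal D_kf$. In the rest of this section $k=1$, and we write $s,z$ for $t_1,z_1$.

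Let $\mathcal B$ be the localization of $\mathbb C[x^{\pm1},s^{\pm1}]$ at all binomials $1-cx^as^b$ with $(a,b)\ne0$. It is factorial of dimension one, hence principal. If an irreducible polynomial is preserved up to a unit by some $\sigma^iz^j\ne1$, then its support lies on a line, so it is a binomial. Thus the group $\mathbb Z^2=\langle\sigma,z\rangle$ acts freely on the non-zero primes of $\mathcal B$.

**Lemma 1.4.** *A holonomic $f\in\mathcal G_1$ belongs to a $\mathcal B$-lattice of $V(f)$ which is invariant under $\mathbb Z^2$.*

*Proof.* Let $\Lambda$ be any lattice. The lattices $\sigma\Lambda$ and $z\Lambda$ agree with $\Lambda$ outside a finite set of primes. Fix a prime $\mathfrak p$. Since the action is free, the function $g\mapsto(g\Lambda)_{\mathfrak p}$ changes along only finitely many edges of the grid $\mathbb Z^2$. It therefore has a constant value $\Lambda^\infty_{\mathfrak p}$ outside a finite set.

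These values are equivariant. They differ from $\Lambda_{\mathfrak p}$ on finitely many orbits, and at finitely many primes in each orbit. So they define an invariant lattice $\Lambda^\infty$.

Suppose that $f\notin\Lambda^\infty$. Then the image of $\mathcal D_1f$ in $V(f)/\Lambda^\infty$ contains an element whose annihilator in $\mathbb C[x^{\pm1},s^{\pm1}]$ is generated by a prime of $\mathcal B$. This element generates a commutative module of at least linear growth. The translates of this module under $\mathbb Z^2$ belong to distinct primes, so their sum is direct. This gives at least cubic growth, a contradiction. ∎

**Proposition 1.5.** *Let $f\in\mathcal G_1$ be holonomic. Suppose that it is killed by $P\in\mathbb C[x,s^{\pm1}]\langle\sigma^{\pm1}\rangle$ with $P|_{x=0}=d(s)\,b(s,\sigma)$ and $d\neq0$. Then, for some $k$, the germ $f(n,1)$ is killed by an operator $P'\in\mathbb C[x]\langle\sigma^{\pm1}\rangle$ with*
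$$P'|_{x=0}=\prod_{i=0}^{k-1}b(1,q^{-i}\sigma).$$

The point is that $d(1)$ may vanish.

*Proof.* Take a basis of the lattice of Lemma 1.4, and let $M_0$ be the $\mathbb C[x,s^{\pm1}]\langle\sigma^{\pm1}\rangle$-module it generates. The quotient $M_0/xM_0$ is finitely generated over the commutative ring $\mathbb C[s^{\pm1},\sigma^{\pm1}]$, so it has finitely many associated primes. Hence it has no $(s-q^j)$-torsion for some $j$. Equivalently, $z^jM_0/xz^jM_0$ has no $(s-1)$-torsion.

The image of our basis under $z^j$ is again a $\mathcal B$-basis of the lattice. Every element of $\mathcal B$ becomes regular at $(x,s)=(0,1)$ after multiplication by a power of $x(s-1)$. So for large $m$ the finitely generated module
$$M=x^{-m}(s-1)^{-m}\mathcal A'z^jM_0$$
contains $f$. By the choice of $j$, all quotients $M/x^kM$ are torsion-free over $\mathbb C[s]$.

Choose $k$ as in Lemma 1.1 for $\mathcal A'f\subset M$, and put $b_k=\prod_{i<k}b(s,q^{-i}\sigma)$. The hypothesis gives $d^kb_kf\in x^k\mathcal A'f\subset x^kM$. Therefore
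$$b_kf\in x^kM\cap\mathcal A'f\subset x\mathcal A'f .$$
Clear denominators and set $s=1$. ∎

## 2. Rays of state sums

The aim of this section is to bound the exponents of a state sum by the solutions of a piecewise linear system.

Let $\Gamma=\mathbb Z\times\mathbb Z^k$, with first coordinate $n$. A *state sum* is given by the following data:

- finitely many linear forms $L_i\colon\Gamma\to\mathbb Z$, with signs $\varepsilon_i=\pm1$;
- an integer-valued polynomial $Q(y)=\frac12B(y,y)+Q_1(y)$, where $B$ is symmetric bilinear and $Q_1$ is linear;
- a character $\varsigma\colon\Gamma\to\{\pm1\}$.

Let $C\subset\Gamma$ be defined by the inequalities $L_i\ge0$ for those $i$ with $\varepsilon_i=-1$. We require that all the $L_i$ be non-negative on $C$, and that $C$ have finitely many points for each value of $n$. Set
$$W(y)=\varsigma(y)\,q^{Q(y)}\prod_i\big(\{L_i(y)\}!\big)^{\varepsilon_i}\quad\text{on }C,\qquad W=0\quad\text{elsewhere},$$
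and
$$J(n,t)=\sum_{a\in\mathbb Z^k}W(n,a)\,t^a .$$

The $q$-holonomic functions are closed under products, affine substitutions and finite multisums, and they include quantum factorials and $q$-powers of quadratic forms [GL]. Applied at $t_j=q^{m_j}$, this shows that $J$ is holonomic. The same holds for $J(n,s^{\nu_1},\dots,s^{\nu_k})$ with $\nu\in\mathbb Z^k$.

**Definition 2.1.** A *ray* is a pair $(\alpha,\lambda)$, with $\alpha\in\Gamma\otimes\mathbb Q$ and $\lambda_i\in\mathbb Q_{\ge0}$, such that $\lambda_iL_i(\alpha)=0$ for all $i$ and
$$B(\alpha,\cdot)+\sum_i\varepsilon_iv_iL_i=0,\qquad\text{where } v_i=\lambda_i-|L_i(\alpha)|. \tag{1}$$
Its *weight* is
$$E(\alpha,\lambda)=Q_1(\alpha)+\tfrac12\sum_i(\varepsilon_iv_i+\lambda_i).$$
A ray $(\eta,\kappa)$ is a *sub-ray* of $(\alpha,\lambda)$ if, for every $i$, the number $L_i(\eta)$ is zero or has the same sign as $L_i(\alpha)$, and $\kappa_i=0$ whenever $\lambda_i=0$. The ray $(\alpha,\lambda)$ is *rigid* if $n(\alpha)>0$ and its only sub-ray with $n(\eta)=0$ is zero.

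Rays can be multiplied by positive rationals, and the weight is homogeneous. The rest of this section proves the next theorem.

**Theorem 2.2.** *The germ $J(n,1)$ is killed by an operator $P\in\mathbb C[x]\langle\sigma^{\pm1}\rangle$ with*
$$P|_{x=0}=\prod_j\big(\sigma^{n(\alpha_j)}-q^{e_j}\big),$$
*where the $(\alpha_j,\lambda_j)$ are rigid rays with $\alpha_j\in\Gamma$, and the $e_j$ are integers with $e_j\ge E(\alpha_j,\lambda_j)$.*

Take $\Bbbk=\mathbb C(t)$ and $V=V(J)$. Translating $W$ by $\mu=(\ell,a)\in\Gamma$ acts on $J$ as $T^\mu=\sigma^\ell t^{-a}$. For an integral linear form $L$, multiplying $W$ by $q^L$ acts on $J$ as a monomial in $x$ and the $z_j$, which we also denote by $q^L$. One has $T^\mu q^L=q^{L(\mu)}q^LT^\mu$.

**Lemma 2.3.** *Up to a unit, every irreducible factor of the characteristic polynomial of $\sigma$ on $\mathcal AJ/x\mathcal AJ$ is $T^\alpha-c$, with $n(\alpha)>0$ and $c\in\mathbb C^*$.*

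*Proof.* View the factor as an irreducible Laurent polynomial $h(t,\sigma)$. For $u\in\mathbb Z^k$, the polynomial $h(q^ut,\sigma)$ is such a factor for the vector $z^uJ$.

Every finitely generated submodule of $V$ lies in $x^{-m}M$ for some $m$, where $M$ is generated by a fixed basis. By Lemma 1.2, only finitely many factors occur, up to units and substitutions $\sigma\mapsto q^j\sigma$. So for $u$ in a subgroup of finite index there is an integer $j(u)$ such that $h(q^ut,q^{j(u)}\sigma)$ is proportional to $h$. Hence the support of $h$ lies on a line. Being irreducible, $h$ is a binomial. ∎

**Proposition 2.4.** *Let $T^\alpha-c$ be as in Lemma 2.3. There are a rigid ray $(\alpha,\lambda)$, an integer $m>0$ and an integer $e\ge mE(\alpha,\lambda)$ such that $c^m=q^e$.*

*Proof.* Among the eigenvalues of $U=T^\alpha$ on $\mathcal AJ/x\mathcal AJ$ which lie in $cq^{\mathbb Z}$, it is enough to treat the one with the lowest power of $q$. Assume that it is $c$.

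Consider the filtration of Lemma 1.2. The germ $J$ has a non-zero class $g\in V_0/V_1$. The graded space $\operatorname{gr}V$ is a $\Bbbk$-vector space, on which $T^\mu$ has degree $0$ and $q^L$ has degree $L(\alpha)$.

*The initial relations.* For $\mu\in\Gamma$, write
$$\prod_i\left(\frac{\{L_i+L_i(\mu)\}!}{\{L_i\}!}\right)^{\varepsilon_i}=\frac{A_\mu^+}{A_\mu^-},$$
where $A^\pm_\mu$ are products of factors $\{L_i+j\}$, with no cancellation between different indices $i$. Then
$$A_\mu^-\,T^\mu J=\pm\, q^{Q(\mu)}q^{B(\mu,\cdot)}A_\mu^+\,J. \tag{2}$$
Indeed, the corresponding identity for $W$ is clear when $y$ and $y+\mu$ are both in $C$ or both outside. If exactly one of them is in $C$, the coefficient of the corresponding value of $W$ contains the factor $\{0\}$.

Let $\theta_i\in\{0,\pm1\}$ be the sign of $L_i(\alpha)$. If $\theta_i\neq0$, the term of lowest degree of $\{L_i+j\}$ is the invertible operator $-\theta_iq^{-\theta_i(L_i+j)}$. Accordingly, set
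$$\bar Q=Q-\tfrac12\sum_i\varepsilon_i\theta_iL_i(L_i+1),$$
with bilinear form $\bar B$ and linear part $\bar Q_1$. Let $\bar A^\pm_\mu$ be the product of those factors of $A^\pm_\mu$ for which $\theta_i=0$. The terms of lowest degree in (2) give
$$\bar A_\mu^+g=0\qquad\text{if }\bar B(\mu,\alpha)<0, \tag{3}$$
$$\bar A_\mu^-T^\mu g=\pm\, q^{\bar Q(\mu)}q^{\bar B(\mu,\cdot)}\bar A_\mu^+g\qquad\text{if }\bar B(\mu,\alpha)=0. \tag{4}$$

*The ray.* Let $\mathcal C$ be the commutative algebra generated by the $q^{\pm L_i}$ with $\theta_i=0$. Choose a non-zero $g'\in\mathcal Cg$ whose annihilator $\mathfrak p\subset\mathcal C$ is prime. Let $I$ be the set of indices $i$ such that $\theta_i=0$ and $\{L_i+j_i\}\in\mathfrak p$ for some integer $j_i$ satisfying
$$\varepsilon_ij_i\ge\tfrac12(1+\varepsilon_i). \tag{5}$$
For $i\in I$, one has $q^{2L_i}g'=q^{-2j_i}g'$.

Each factor $\{L_i+j\}$ of $\bar A^+_\mu$ satisfies (5) and $\varepsilon_iL_i(\mu)>0$. So by (3), whenever $\bar B(\mu,\alpha)<0$ there is an $i\in I$ with $\varepsilon_iL_i(\mu)>0$. Farkas' lemma gives
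$$\bar B(\alpha,\cdot)=-\sum_{i\in I}\varepsilon_i\lambda_iL_i,\qquad\lambda_i\in\mathbb Q_{\ge0}.$$
By Carathéodory's theorem, we may assume that the $L_i$ with $\lambda_i>0$ are linearly independent. Set $\lambda_i=0$ for $i\notin I$. The last display is then equation (1), so $(\alpha,\lambda)$ is a ray.

*Rigidity and the weight.* Let $(\eta,\kappa)$ be a sub-ray, scaled so that $\eta\in\Gamma$ and the $\kappa_i$ are even integers. Equation (1) for this sub-ray reads $\bar B(\eta,\cdot)=-\sum\varepsilon_i\kappa_iL_i$. It follows that $\bar B(\eta,\alpha)=\bar B(\eta,\eta)=0$. Moreover $\bar A^\pm_\eta=1$, and $T^\eta$ commutes with $\mathcal C$. Thus (4) gives
$$T^\eta g'=\pm\, q^{\bar Q_1(\eta)+\sum_i\varepsilon_i\kappa_ij_i}\,g'. \tag{6}$$

If $n(\eta)=0$, then $T^\eta$ is a monomial in $t$, hence a scalar in $\Bbbk$. By (6) it is constant, so $\eta=0$. Linear independence then gives $\kappa=0$. This proves rigidity.

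Finally, take $(\eta,\kappa)=m(\alpha,\lambda)$ with $m$ sufficiently divisible. Since a power of $T^\alpha-c$ kills $g'$, equation (6) gives $c^m=\pm q^e$. By (5),
$$\frac em\ge Q_1(\alpha)-\tfrac12\sum_i\varepsilon_i|L_i(\alpha)|+\tfrac12\sum_i(1+\varepsilon_i)\lambda_i=E(\alpha,\lambda).$$
Doubling $m$ removes the sign. ∎

*Proof of Theorem 2.2.* By Proposition 2.4, the characteristic polynomial of Lemma 2.3 divides a product $b=\prod_j(T^{\alpha_j}-q^{e_j})$, with $(\alpha_j,\lambda_j)$ and $e_j$ as in the statement. So $bJ\in x\mathcal AJ$. Clearing denominators gives a polynomial operator which kills $J$ and equals $d(t)\,b$ at $x=0$, with $d\ne0$. Choose $\nu\in\mathbb Z^k$ such that $d(s^\nu)\neq0$, and apply Proposition 1.5 to $J(n,s^\nu)$. ∎

## 3. Surfaces

The aim of this section is to interpret the rigid rays of the colored Jones polynomial as surfaces. Denote by $J_n(K)$ the unnormalized colored Jones polynomial for the representation of dimension $n+1$.

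**Theorem 3.1.** *If $K$ is a non-trivial knot, then the germ $J_n(K)$ is killed by an operator $P\in\mathbb Z[q^{\pm1},x]\langle\sigma^{\pm1}\rangle$ with*
$$P|_{x=0}=d(q)\prod_j(\sigma^{\ell_j}-q^{e_j}),\qquad d\neq0,\quad \ell_j>0,\quad e_j\ge0 .$$

For the unknot, $J_n$ is proportional to $qx-q^{-1}x^{-1}$. So $q^{-1}$ is a root of $P|_{x=0}$ for every operator $P$ which kills it, and the conclusion fails.

**Notation 3.2.** Present $K$ as the closure, on the right, of an upward braid with at least one crossing. View the diagram on $S^2$. Let $\mathrm{sg}(c)$ be the sign of a crossing $c$, and let $\mathrm{wr}$ be the writhe.

The edges of the diagram are called *segments*. Put $\delta_s=1$ if the segment $s$ goes from an undercrossing to an overcrossing, $\delta_s=-1$ in the opposite case, and $\delta_s=0$ otherwise.

Let $\Gamma$ be the lattice of pairs $(n,a)$, where $a=(a_s)$ is an integer flow on the diagram. Let $k_c$ be the amount by which the flow on the over-strand decreases at $c$.

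Let $R_0$ and $R_\infty$ be the regions to the left and to the right of the braid. Define $\rho$ on the regions by $\rho_{R_0}=0$ and
$$\rho_{\mathrm{right}(s)}-\rho_{\mathrm{left}(s)}=2a_s-n .$$
The four regions at a crossing are indicated by arrows. One has
$$2\,\mathrm{sg}(c)\,k_c=\rho_\uparrow+\rho_\downarrow-\rho_\leftarrow-\rho_\rightarrow. \tag{7}$$

**Lemma 3.3.** *The polynomial $J_n(K)$ is a state sum in the sense of Section 2, with*
$$W=\pm\, q^Q\prod_s\left(\frac{\{a_s\}!}{\{n-a_s\}!}\right)^{\delta_s}\prod_c\frac1{\{k_c\}!}$$
*and*
$$Q=\sum_c\mathrm{sg}(c)\left(\frac{(\rho_\rightarrow-\rho_\leftarrow)^2-(\rho_\uparrow-\rho_\downarrow)^2}{8}-\frac{k_c}2\right)-\mathrm{wr}\,\frac{n(n+2)}2-\rho_{R_\infty}.$$

*Proof.* We use the standard $R$-matrix
$$q^{H\otimes H/2}\sum_k\frac{\{1\}^{2k}}{\{k\}!}\,q^{k(k-1)/2}\,\mathsf E^k\otimes\mathsf F^k,$$
where $\mathsf Ee_a=[a]e_{a-1}$, $\mathsf Fe_a=[n-a]e_{a+1}$, and $e_a$ has weight $H_a=n-2a$. Suppose that the over-strand changes from $a$ to $a'=a-k$, and the under-strand from $b$ to $b'=b+k$. The matrix entry is
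$$\frac{\{a\}!\,\{n-b\}!}{\{a'\}!\,\{n-b'\}!\,\{k\}!}$$
times $q^{(H_{a'}H_{b'}+k(k-1))/2}$ at a positive crossing, and times $(-1)^kq^{-(H_aH_b+k(k-1))/2}$ at a negative one. In both cases the exponent of $q$ is
$$\mathrm{sg}(c)\left(\frac{(H_a+H_{a'})(H_b+H_{b'})}8-\frac k2\right)+\frac{H_a^2+H_b^2-H_{a'}^2-H_{b'}^2}8 .$$
The last fraction cancels in the sum over crossings, and the factorials of the segments with $\delta_s=0$ cancel in the product. The quantum trace contributes $q^{-\rho_{R_\infty}}$, and the framing contributes $q^{-\mathrm{wr}\,n(n+2)/2}$.

The denominators impose $k_c\ge0$. They also impose $a_s\ge0$ at the end of each overpass and $a_s\le n$ at the end of each underpass. Labels decrease along overpasses and increase along underpasses, so all of them lie between $0$ and $n$. ∎

For a pair $(\alpha,\lambda)$, write $n,a_s,k_c,\rho_R$ for the values of these forms at $\alpha$. The numbers $\lambda_i$ and $v_i$ are denoted as follows:

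- $\lambda_c,v_c$ for the form $k_c$;
- $\lambda_s,v_s$ for the form $a_s$, when $\delta_s\ne0$;
- $\lambda'_s,v'_s$ for the form $n-a_s$, when $\delta_s\ne0$.

Let $w_R=\rho_R+w_{R_0}$, where the constant $w_{R_0}$ is arbitrary. Let $\Sigma_c$ be the sum of the four values of $w$ at $c$, and let $\Sigma_s$ be the sum of the two values along $s$.

**Lemma 3.4.** *Equation (1) holds if and only if the following two conditions hold.*

*(i) One has $\sum_s\delta_s(v_s-v'_s)=2n\,\mathrm{wr}$.*

*(ii) There are numbers $\pi_c^+$ and $\pi_c^-$, attached to the over-strand and the under-strand of each crossing, such that*
$$\pi^+_c+\pi^-_c=\tfrac12\Sigma_c-v_c .$$
*The two numbers at the ends of a segment $s$ are equal if $\delta_s=0$, and have sum $\Sigma_s-v_s-v'_s$ otherwise.*

*Proof.* Evaluating (1) on the vector with $n=2$ and all $a_s=1$ gives (i).

It remains to evaluate (1) on vectors $\dot y=(0,\dot a)$. We claim that
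$$B(\alpha,\dot y)=\tfrac12\sum_c\dot k_c\Sigma_c-\sum_s\delta_s\dot a_s\Sigma_s. \tag{8}$$
Split the term of each segment between its two ends. A crossing with over-strand $o\to o'$ and under-strand $u\to u'$ then receives
$$\tfrac12\big(\dot k_c\Sigma_c-\dot a_o\Sigma_o+\dot a_{o'}\Sigma_{o'}+\dot a_u\Sigma_u-\dot a_{u'}\Sigma_{u'}\big).$$
Substituting (7) and $2\dot a_s=\dot\rho_{\mathrm{right}(s)}-\dot\rho_{\mathrm{left}(s)}$ turns this into
$$\tfrac14\,\mathrm{sg}(c)\big((\rho_\rightarrow-\rho_\leftarrow)(\dot\rho_\rightarrow-\dot\rho_\leftarrow)-(\rho_\uparrow-\rho_\downarrow)(\dot\rho_\uparrow-\dot\rho_\downarrow)\big).$$
This proves (8). Hence the remaining equations are
$$\sum_s\dot a_s\,\delta_s(\Sigma_s-v_s-v'_s)=\sum_c\dot k_c\big(\tfrac12\Sigma_c-v_c\big)\qquad\text{for all flows }\dot a .$$

Flows are the cycles of the graph formed by $K$ and one vertical edge at each crossing. Consider the cochain with value $\delta_s(\Sigma_s-v_s-v'_s)$ on $s$ and value $\frac12\Sigma_c-v_c$ on the upward edge at $c$. The equations say that it vanishes on cycles, that is, that it has a primitive. Calling the values of a primitive $\pi^+_c$ and $-\pi^-_c$ gives (ii). ∎

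**Proposition 3.5.** *Let $(\alpha,\lambda)$ be a rigid ray. After scaling it, there is a compact surface $S_1$, properly embedded in the exterior of $K$, with the following properties. It has no closed component, its boundary consists of $n$ preferred longitudes, and $\chi(S_1)\ge-E(\alpha,\lambda)$.*

*Proof.* View $S^3$ as the suspension of $S^2$, with poles $P_+$ above and $P_-$ below. Suspend the cell decomposition dual to the diagram. This gives an *axis* for each region, a *bigon* for each segment and a *ball* for each crossing. Remove a thin tube around $K$, so that each bigon has one hole. We build a surface $S$ which meets the axis of each region $R$ in $w_R$ points.

*Bigons.* A *standard system* of arcs in the bigon of $s$ has $u_+$ arcs joining the two axes above the hole, and $u_-$ arcs joining them below. Between these, it has the following arcs.

- If $0\le a_s\le n$, there are $a_s$ arcs from the hole to the right axis and $n-a_s$ arcs from the hole to the left axis.
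- If $a_s>n$, there are $n$ arcs from the hole to the right axis. There are also $a_s-n$ arcs which leave that axis, go around the hole and return to it.
- If $a_s<0$, the same holds with the left axis and $|a_s|$ returning arcs.

The numbers of points on the two axes are the prescribed ones exactly when
$$\Sigma_s=2(u_++u_-)+|a_s|+|n-a_s| .$$
Let $p_\pm$ be the loop in the bigon which is based at $P_\pm$ and surrounds the hole. In minimal position it meets the system in
$$\pi^\pm=2u_\pm+|a_s|+|n-a_s|$$
points. It cuts the bigon into a triangle and a holed monogon. In the triangle the arcs are normal. The monogon contains $n$ arcs ending on the hole, and $(\pi^\pm-n)/2$ arcs cutting off its corner.

Given the $w_R$, either number $\pi^\pm$ determines the system. At each end of each segment, take the system determined by the number $\pi_c^\pm$ of Lemma 3.4. Adding one constant to all the $w_R$ and $\pi^\pm_c$ preserves (ii). So, after scaling the ray and adding a large constant, we may assume that all multiplicities are non-negative integers and that all the $\lambda_i$ are even.

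*Balls.* In the ball of $c$, the loops $p_+$ of the two bigons met by the over-strand cobound a strip passing just below that strand. This strip cuts off a product of a holed monogon with an interval, pinched at $P_+$. There we take $S$ to be a product. Do the same with $p_-$ and the under-strand.

After collapsing the two strips to edges, the rest of the ball is a tetrahedron. The sums of the weights on its three pairs of opposite edges are
$$w_\uparrow+w_\downarrow,\qquad w_\leftarrow+w_\rightarrow,\qquad \pi^+_c+\pi^-_c .$$
By (7) and (ii), the third sum is the larger of the first two, minus $\lambda_c$. Also, $\lambda_c>0$ only if the first two are equal. Thus the maximum is attained at least twice. This is the condition for the normal arcs on the faces to bound disjoint normal triangles and quadrilaterals, and we insert these discs. Their number is half the sum of the largest and the smallest of the three sums, namely $\frac12(\Sigma_c-\lambda_c)$.

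*Segments.* If $\delta_s=0$, the systems at the two ends of $s$ coincide; put $\mu_s=0$. Otherwise put $\mu_s=\frac12(\lambda_s+\lambda'_s)$. By (ii), the systems differ only in $\mu_s$ arcs. These pass above the hole at the undercrossing end, and below it at the overcrossing end.

If $\mu_s>0$, then $a_s$ is $0$ or $n$, so one side of the hole is free of arcs. Thicken the bigon, and perform the following move $\mu_s$ times.

1. Push the lowest upper arc onto the hole, where it splits in two.
2. Slide the end of the half which lies on the free side down that side.
3. Join it to the end of the lowest arc issuing from the hole, and lift the joined arc off the hole.

This turns one standard system into the next, and completes the construction of $S$.

*The boundary.* Along each piece of the tube, $\partial S$ consists of $n$ arcs running from one end to the other. Gather them near the bottom of the tube at overcrossings, and near the top at undercrossings.

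Suppose that $\delta_s=1$. An arc on the right side of the hole makes a right-handed half-turn, and an arc on the left side makes a left-handed one. The number of right arcs minus the number of left arcs is $|a_s|-|n-a_s|$. Each move adds one full turn in total, which is left-handed if $a_s=0$ and right-handed if $a_s=n$. All signs are reversed when $\delta_s=-1$. Therefore, by (i),
$$\mathrm{lk}(\partial S,K)=n\,\mathrm{wr}-\tfrac12\sum_s\delta_s(v_s-v'_s)=0 .$$
So $\partial S$ consists of $n$ preferred longitudes.

*The Euler characteristic.* The part of $S$ in the ball of $c$ has Euler characteristic
$$\chi_c=\frac{\Sigma_c-\lambda_c}2-\frac{\pi_c^+-n}2-\frac{\pi^-_c-n}2=\frac{\Sigma_c}4+\frac{v_c-\lambda_c}2+n .$$
The bigon of $s$ contains $\frac12(\Sigma_s+n)$ arcs, and each move lowers the Euler characteristic by one. There are twice as many segments as crossings, and $\sum_s\Sigma_s=\sum_c\Sigma_c$. Hence
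$$\begin{aligned}\chi(S)&=\sum_Rw_R-\sum_s\Big(\frac{\Sigma_s+n}2+\mu_s\Big)+\sum_c\chi_c\\&=\sum_Rw_R-\tfrac14\sum_c\Sigma_c+\tfrac12\sum_cv_c-\tfrac12\sum_i\lambda_i .\end{aligned}$$
Every region other than $R_0$ and $R_\infty$ has exactly one top corner and one bottom corner. So, by (7),
$$\sum_Rw_R-\tfrac14\sum_c\Sigma_c=w_{R_0}+w_{R_\infty}+\tfrac12\sum_c\mathrm{sg}(c)k_c .$$
On the other hand, Lemma 3.3 and (i) give
$$-E(\alpha,\lambda)=\tfrac12\sum_c\mathrm{sg}(c)k_c+\rho_{R_\infty}+\tfrac12\sum_cv_c-\tfrac12\sum_i\lambda_i .$$
We conclude that
$$\chi(S)=-E(\alpha,\lambda)+2w_{R_0}. \tag{9}$$

*Closed components.* Let $S_0$ be their union. It misses the tube, so it takes no part in the moves. It meets the bigons in standard systems with $n=0$. Its weights $w^0_R$ on the axes define a vector $\eta$ with $n(\eta)=0$. Its weights on the loops $p_\pm$ satisfy (ii), for some $\kappa_c\ge0$ and with $\kappa_s=\kappa'_s=0$. Condition (i) is then trivial. So $(\eta,\kappa)$ is a ray.

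It is a sub-ray of $(\alpha,\lambda)$. Indeed, the quadrilaterals of $S_0$ have the same types as those of $S$, which gives the conditions on $k_c$ and $\kappa_c$. Also $a_s(\eta)>0$ requires a returning arc on the right, and so $a_s>n$. Likewise $a_s(\eta)<0$ requires $a_s<0$.

By rigidity, $(\eta,\kappa)=0$. The count (9) applies to $S_0$ and gives $\chi(S_0)=2w^0_{R_0}$. Therefore $S_1=S\setminus S_0$ satisfies
$$\chi(S_1)=-E(\alpha,\lambda)+2(w_{R_0}-w^0_{R_0})\ge-E(\alpha,\lambda).\qquad∎$$

*Proof of Theorem 3.1.* If a rigid ray had negative weight, a component of $S_1$ would be a disc bounded by a longitude, and $K$ would be trivial. So Theorem 2.2 gives an operator of the required form, with complex coefficients. Apply a $\mathbb Q(q)$-linear projection $\mathbb C\to\mathbb Q(q)$ to its coefficients and clear denominators. ∎

## 4. Non semi-simple invariants

From now on $q$ is a formal variable. The aim of this section is to prove the following theorem.

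**Theorem 4.1.** *For every non-trivial knot $K$ there is an $\epsilon>0$ such that $\deg LG_N(K)\ge\epsilon N$ for all sufficiently large even $N$.*

**Corollary 4.2.** *A knot is trivial if and only if $\deg LG_N(K)=o(N)$. If $g(K)\le1$, then $g(K)=\lceil\deg LG_N(K)/2N\rceil$ for all large even $N$.*

The corollary follows from the theorem and the bound $\deg LG_N\le2Ng$ of [GLN]. We also use the following symmetry [GLN, Proposition 3.3]: for $N\ge2$, the polynomial $LG_N$ is invariant under $x^2\mapsto q^lx^{-2}$ for some integer $l$.

Present $K$ as a braid closure, and cut it open along an outer strand. A *state* $y$ is a flow by non-negative integers, vanishing at the two ends, in which at each crossing a prescribed strand gives $k\ge0$ units to the other one. Let $a$ be the incoming label of the giving strand, and $b$ that of the other. In Appendix A we obtain a series
$$F=\sum_y\varsigma(y)\,x^{l(y)}q^{Q'(y)}\prod_c\begin{bmatrix}a\\k\end{bmatrix}\prod_{j=0}^{k-1}\big(xq^{-b-j}-x^{-1}q^{b+j}\big). \tag{10}$$
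Here $\varsigma$ is a sign character, $l$ is an integral linear form, and $Q'$ is an integer-valued polynomial of degree at most two with $Q'(0)=0$.

Let $p\ge3$ be an odd integer and $\zeta$ a primitive $p$th root of unity. Denote by $F_p(x)$ the sum (10) at $q=\zeta$, restricted to the states whose labels are all less than $p$. Proposition A.1 gives an integer $h$ such that
$$(x^{-h}F)\big|_{x=q^n}=\frac{J_n(\overline K)}{[n+1]}\quad(n\ge0),\qquad LG_{p-1}(K;x,\zeta)=x^{(p-1)h}F_p(x), \tag{11}$$
where $\overline K$ is the mirror image of $K$.

Let $\widehat R$ be the completion of $\mathbb C[x^{\pm1},q^{\pm1}]$ at the ideal $(x^p-1,q-\zeta)$. It is a product of $p$ rings of power series in two variables, and $\sigma$ acts on it. The product of $p$ consecutive factors in (10) lies in this ideal, and all labels of a state are at most $\sum_ck_c$. So $F$ converges in $\widehat R$.

**Lemma 4.3.** *In $\widehat R/(q-\zeta)$ one has $F=F_p\,G$, where $G$ is invertible and fixed by $\sigma$.*

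*Proof.* Write each label as $a=\bar a+pa^*$ with $0\le\bar a<p$, and likewise for $k$. At $q=\zeta$ one has
$$\begin{bmatrix}a\\k\end{bmatrix}=\begin{bmatrix}\bar a\\\bar k\end{bmatrix}\binom{a^*}{k^*},\qquad\prod_{j=0}^{p-1}(x\zeta^{-j}-x^{-1}\zeta^j)=x^p-x^{-p}.$$
So a non-zero term has $\bar k\le\bar a$ at every crossing. The sum of the residues across a level of the braid is then unchanged at a crossing, unless $\bar b+\bar k\ge p$, in which case it drops. This sum is the same at the top and at the bottom, so it never drops.

It follows that the non-zero terms have $y=\bar y+py^*$, where $\bar y$ is a state with labels less than $p$ and $y^*$ is an arbitrary state. Since $p$ is odd, $Q'(y)\equiv Q'(\bar y)$ modulo $p$. Therefore $F=F_pG$, with
$$G=\sum_{y^*}\varsigma(y^*)\,x^{p\,l(y^*)}\prod_c\binom{a^*}{k^*}(x^p-x^{-p})^{k^*}.$$
This series is fixed by $\sigma$ and is congruent to $1$ modulo $x^p-1$. ∎

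*Proof of Theorem 4.1.* Let $P$ be the operator of Theorem 3.1 for $\overline K$. Take $p$ odd and so large that $d(\zeta)\neq0$.

By (11), the element $P\big((qx-q^{-1}x^{-1})\,x^{-h}F\big)$ of $\widehat R$ vanishes at $x=q^n$ for all large $n$. A non-zero power series in two variables has finitely many prime factors, so this element is zero. Now set $q=\zeta$. The units $G$ and $x^{ph}$ are fixed by $\sigma$. So Lemma 4.3 and (11) show that $P|_{q=\zeta}$ kills the Laurent polynomial
$$u(x)=(\zeta x-\zeta^{-1}x^{-1})\,LG_{p-1}(K;x,\zeta).$$

The polynomial $LG_{p-1}(K;x,\zeta)$ is not zero, since $F|_{x=1}=1$. Let $-D$ be its lowest exponent. The symmetry of $LG_{p-1}$ gives
$$0\le D\le\deg LG_{p-1}(K).$$

The lowest term of the equation $Pu=0$ shows that $\zeta^{-D-1}$ is a root of $P|_{x=0,\,q=\zeta}$. Thus $p$ divides $\ell_j(D+1)+e_j$ for some $j$. This integer is positive, because $e_j\ge0$. So it is at least $p$, and
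$$\deg LG_{p-1}(K)\ge\min_j\frac{p-e_j}{\ell_j}-1 .$$
The $\ell_j$ and $e_j$ do not depend on $p$. Hence any positive $\epsilon<\min_j1/\ell_j$ works. ∎

**Remark 4.4.** Up to normalization, $F_p$ is the Akutsu–Deguchi–Ohtsuki invariant of order $p$ (see [W]). The proof shows that its degree also grows linearly along odd $p$.

## Appendix A. Braids and skew Howe duality

We use quantum skew Howe duality in the following form [CKM, QS]. Let $\mathsf V$ be $\mathbb C_q^{N|1}$ with $N\ge0$, or $\mathbb C_q^{0|2}$. We refer to the second case as $N=-1$. In both cases the last basis vector is odd. Let $\mathsf\Lambda$ and $\mathsf S$ be the quantum exterior and symmetric algebras of the standard representation of $U_q(\mathfrak{gl}_m)$. Put $X_N=\mathsf\Lambda^{\otimes N}$ for $N\ge0$, and $X_{-1}=\mathsf S$.

The space $(\Lambda_q\mathsf V)^{\otimes m}$ is a $U_q(\mathfrak{gl}_m)$-module isomorphic to $X_N\otimes\mathsf S$, with one tensor factor for each basis vector of $\mathsf V$. The monomial bases correspond up to scalars. The weight space $(n,\dots,n)$ is $(\Lambda^n_q\mathsf V)^{\otimes m}$. On it, the crossings of [RW] act as Lusztig's operators $T_i^{\pm1}$, up to scalars depending only on $n$.

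On a tensor product, $T_i^{\pm1}$ is the product of $T_i^{\pm1}\otimes T_i^{\pm1}$ with a sum
$$\sum_k(\pm1)^kq^{\pm k(k-1)/2}\{k\}!\;\mathsf E_i^{(k)}\otimes\mathsf F_i^{(k)},$$
or with the same sum with $\mathsf E$ and $\mathsf F$ exchanged [L, §5.3].

On a monomial of $\mathsf S$, a divided power which removes $k$ from an exponent $a$ has coefficient $\left[\begin{smallmatrix}a\\k\end{smallmatrix}\right]$. The operator $T_i^{\pm1}$ exchanges two exponents $a,b$. It multiplies by $(-1)^aq^{\pm(ab+a)}$, up to exchanging $a$ and $b$.

**Proposition A.1.** *There are a series $F$ of the form (10) and an integer $h$ for which (11) holds for every odd $p\ge3$.*

*Proof.* Let $\beta$ be a braid on $m$ strands whose closure is $K$. Let $X$ be a finite-dimensional weight module over Lusztig's integral form. For large $n$, the weight space $(n,\dots,n)$ of $X\otimes\mathsf S$ is identified with $X$, because the weight spaces of $\mathsf S$ are lines.

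Divide the action of a crossing on this weight space by its value for the trivial module. One has
$$\{k\}!\begin{bmatrix}n-b\\k\end{bmatrix}=\prod_{j=0}^{k-1}(xq^{-b-j}-x^{-1}q^{b+j}),\qquad x=q^n .$$
So the result is a sum of operators $T_i^{\pm1}\mathsf E_i^{(k)}$ or $T_i^{\pm1}\mathsf F_i^{(k)}$ on $X$. Their coefficients lie in $\mathbb Z[x^{\pm1},q^{\pm1}]$ and depend only on $k$ and on the weight.

Let $R_\beta$ be the product of these operators along $\beta$. Let $\Pi$ be the projection onto the weights whose coordinate on the open strand is zero. Set
$$\Theta(X)=\operatorname{tr}_X(\Pi R_\beta).$$
This definition makes sense after specializing $q$, and it is additive in exact sequences. Simple modules have distinct highest weights, so $\Theta(X)$ depends only on the character of $X$.

The quantum supertrace weights the basis vectors of $\mathsf V$ as follows (see [RW, §2]):

- for $N\ge0$, by $q^{N},q^{N-2},\dots,q^{2-N}$, in some order, and by $-q^N$ on the last vector;
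- for $N=-1$, by $-q$, and by $-q^{-1}$ on the last vector.

With the opposite convention all these weights are inverted, and the argument is the same. Let $\mathsf g$ be the operator on $X_N$ obtained by dividing them by the last one. It acts by a scalar on each multi-homogeneous summand. Write $\Theta(\mathsf g,X_N)$ for the corresponding weighted sum of values of $\Theta$.

Evaluate the open knot on the $n$th power of the last basis vector. Apart from $\Theta(\mathsf g,X_N)$, the rank $N$ enters in two places: the factor $(-q^N)^n$ of each closed strand, and the framing factor $q^{\pm n(N-n)}$ of each crossing. The invariant is $1$ for $N=0$. Hence it equals
$$x^{Nh}\,\Theta(\mathsf g,X_N)\qquad\text{at }x=q^n,$$
for an integer $h$ depending only on $\beta$.

For $N\ge0$ and $n\ge N$, this is $LG_N$. For $N=-1$, define $F=\Theta(\mathsf g,\mathsf S)$. Expanding in monomials shows that $F$ has the form (10). At $x=q^n$ the states with a label greater than $n$ contribute zero, since such a label is first reached along the knot through a factor $\{0\}$. The renormalized $\mathfrak{gl}_{0|2}$-invariant is $J_n(\overline K)/[n+1]$ [RW, §2]. This proves the first identity of (11).

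Now let $q=\zeta$ and $N=p-1$. In variables $\xi_1,\dots,\xi_m$, the weighted character of $X_N$ is
$$\prod_{i=1}^m\prod_{j=0}^{p-2}(1-\zeta^{-2j}\xi_i)=\prod_{i=1}^m\frac{1-\xi_i^p}{1-\zeta^2\xi_i}=\prod_{i=1}^m\sum_{a=0}^{p-1}(\zeta^2\xi_i)^a .$$
The right-hand side is the weighted character of the quotient of $X_{-1}=\mathsf S$ by the monomials having an exponent at least $p$. These monomials span a submodule, by the binomial identity used in Lemma 4.3. The weighted value of $\Theta$ on the quotient is $F_p$. This proves the second identity. ∎

## References

[CC] A. Carmi, E. Cohen, *The Jones–Vassiliev polynomial and asymptotically almost-sure unknot detection*, arXiv:2606.22410.

[CKM] S. Cautis, J. Kamnitzer, S. Morrison, *Webs and quantum skew Howe duality*, Math. Ann. 360 (2014).

[DG] R. Detcherry, S. Garoufalidis, *A diagrammatic approach to the AJ conjecture*, Math. Ann. 378 (2020).

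[GHHR] S. Garoufalidis, C. Hodgson, N. Hoffman, J. H. Rubinstein, *The 3D-index and normal surfaces*, Illinois J. Math. 60 (2016).

[GL] S. Garoufalidis, T. T. Q. Lê, *A survey of $q$-holonomic functions*, Enseign. Math. 62 (2016).

[GLN] S. Garoufalidis, D. López Neumann, *Genus bounds for knot polynomials of Lie superalgebras*, arXiv:2607.11735.

[GP1] N. Geer, B. Patureau-Mirand, *On the colored HOMFLY-PT, multivariable and Kashaev link invariants*, Commun. Contemp. Math. 10 (2008).

[GP2] N. Geer, B. Patureau-Mirand, *Multivariable link invariants arising from Lie superalgebras of type I*, J. Knot Theory Ramifications 19 (2010); see also [GP1].

[KaT] E. Kalfagianni, A. T. Tran, *Knot cabling and the degree of the colored Jones polynomial*, New York J. Math. 21 (2015).

[KP] B.-M. Kohli, B. Patureau-Mirand, *Other quantum relatives of the Alexander polynomial through the Links–Gould invariants*, Proc. Amer. Math. Soc. 145 (2017).

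[KT] B.-M. Kohli, G. Tahar, *A lower bound for the genus of a knot using the Links–Gould invariant*, preprint, 2023.

[L] G. Lusztig, *Introduction to quantum groups*, Birkhäuser, 1993.

[OS] P. Ozsváth, Z. Szabó, *Holomorphic disks and genus bounds*, Geom. Topol. 8 (2004).

[QS] H. Queffelec, A. Sartori, *Mixed quantum skew Howe duality and link invariants of type A*, J. Pure Appl. Algebra 223 (2019).

[RW] L.-H. Robert, E. Wagner, *State sums for some super quantum link invariants*, arXiv preprint, 2019.

[T] S. Tillmann, *Degenerations of ideal hyperbolic triangulations*, Math. Z. 272 (2012).

[W] S. Willetts, *A unification of the ADO and colored Jones polynomials of a knot*, Quantum Topol. 13 (2022).
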